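\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{conventions}[subsection]{Notations and Conventions}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{anitem}[subsubsection]{}
\newtheorem{blank}[subsection]{}

\newcommand{\bb}{\mathbb}
\newcommand{\s}{\mathscr}
\newcommand{\Ql}{\overline{\bb Q}_{\ell}}
\newcommand{\Fp}{\overline{\bb F}_p}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Hodge Positivity for Motivated Cycles in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hodge--Riemann inequalities for Andr\'e's motivated cycles in
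positive characteristic, with respect to a real character of the ring of their
intersection numbers, and obtain a hard Lefschetz theorem for real ample classes.
\end{abstract}

\section{Introduction}

Weil's proof of the Riemann hypothesis for curves rests on the inequality
$\Tr(uu^{\dagger})\ge0$ for correspondences. Over $\bb C,$ Serre \cite{Se}
derived this inequality in every dimension from the Hodge--Riemann relations.
Grothendieck \cite{Gro} proposed to reach it in characteristic $p$ through two
\textit{standard conjectures} (see \cite{Kl}). The one of Lefschetz type says
that the inverses of the hard Lefschetz isomorphisms are algebraic. The one of
Hodge type prescribes the sign of the intersection form on primitive algebraic
classes. The latter is classical for surfaces, and Ancona \cite{Anc} proved it,
modulo numerical equivalence, for abelian fourfolds. Milne \cite{Mi2} reduced it
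for abelian varieties to the Hodge conjecture for CM abelian varieties, a proof
of which is announced in \cite{OAI}. These results concern algebraic classes on
varieties for which the conjecture of Lefschetz type is known.

Andr\'e \cite{An} bypassed the conjecture of Lefschetz type by adjoining the
missing inverses to the algebraic classes. The resulting \textit{motivated
classes} include $u^{\dagger}$ and the primitive components of every algebraic
class. In characteristic $0$ their positivity comes from Hodge theory. In
characteristic $p$ their intersection numbers are defined as $\ell$-adic
numbers, and the theory has had no polarization (see the appendix of \cite{An}).
We ask whether these numbers can be given signs, for all varieties at once, so
that the Hodge--Riemann inequalities hold. A statement about primitive algebraic
classes does not answer this question, because the classes involved are not
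known to be algebraic.

Our main input is the hard Lefschetz theorem, which Deligne proved by the theory
of weights. For a single cohomology ring it carries no information on signs.
Indeed, the ring
$$
\bb Q[h,x]/(hx,\ x^2+h^4),\qquad \deg h=2,\quad \deg x=4,\quad \int h^4=1,
$$
satisfies Poincar\'e duality and hard Lefschetz like the cohomology of a
fourfold, yet the primitive class $x$ has $\int x^2=-1.$

Let us explain how other varieties rule out such a class. For a pencil
$X\to\bb P^1$ with fiber class $f$ and an ample class $\omega,$ consider the
eigenvalue problem
$$
\omega v=\sigma fv,\qquad 0\ne v\in H^{\dim X-1}(X).
$$
Hard Lefschetz says that $\sigma\ne0.$ Fiber products show that sums and
products of such eigenvalues are again eigenvalues. Hence no non-zero polynomial
with non-negative rational coefficients vanishes on them, and this gives a real
character. A projective bundle over $X\times\bb P^1$ turns an algebraic class
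$x$ with $hx=0$ into two eigenvalues $N\pm\tau,$ where $\tau^2$ is a positive
multiple of the number whose sign we want. Finally, Cramer's rule shows that
every motivated class becomes algebraic after exterior multiplication by a
determinant class, and this determinant class is killed by the polarization.

\begin{remark}
The use of hard Lefschetz on a projective bundle to prove a positivity statement
goes back to Bloch and Gieseker \cite{BG}. The existence of a real character for
an archimedean semiring is classical (Krivine \cite{Kri}; it is also called the
Kadison--Dubois theorem). We recall the usual proof in (\ref{character}).
\end{remark}

Let $\s Q\subset\bb Q_{\ell}$ be the ring of intersection numbers of motivated
classes, and let $\langle\ ,\ \rangle_h$ be the Hodge form attached to an ample
class $h$ (see (\ref{form}) and (\ref{motivated})). For a primitive class
$x\in H^{2m}(X)$ on a variety of dimension $n,$ the number
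$\langle x,x\rangle_h$ is a positive rational multiple of
$(-1)^m\int_Xh^{n-2m}x^2.$ Our result is the following.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0,$ and let
$\ell\ne p.$

(i) There is a ring homomorphism $\varphi:\s Q\to\bb R$ such that
$$
\varphi\big(\langle x,x\rangle_h\big)\ge0
$$
for every smooth projective variety $X$ over $k,$ every ample class $h,$ and
every motivated class $x\in H^{2d}(X).$

(ii) There is an embedding of fields $\jmath:\bb R\to\Ql$ with the following
property. For every smooth projective $X$ of dimension $n,$ all ample classes
$h_1,\dots,h_e$ and all real numbers $t_1,\dots,t_e>0,$ the class
$\omega=\sum\jmath(t_a)h_a$ induces isomorphisms
$$
\omega^{n-i}:H^i(X,\Ql)\overset{\sim}{\longrightarrow}H^{2n-i}(X,\Ql),
\qquad i\le n.
$$
\end{theorem}

No standard conjecture is assumed. We deduce Weil's trace inequality in every
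dimension (\ref{trace}), and two statements in which $\varphi$ does not appear:
Serre's theorem for arbitrary correspondences (\ref{serre}), and an index
theorem for all algebraic classes, primitive or not (\ref{index}). The
inequality in (i) is not claimed to be strict, and we do not prove that
$\s Q=\bb Q$; see (\ref{limits}).

\medskip

\textbf{Organization.} In $\S\ref{sec-pencil}$ we construct the real character
from eigenvalues of pencils. In $\S\ref{sec-positive}$ we realize Hodge norms
by such eigenvalues and prove (\ref{main}). The applications come last.

\begin{conventions}

\begin{anitem}
A \textit{variety} is smooth, projective and equidimensional over $k.$ We write
$H^i(X)$ for $H^i(X,\Ql),$ trivialize the Tate twist, and denote the trace map
by $\int_X.$ An \textit{algebraic class} is a $\bb Q$-linear combination of cycle
classes. An \textit{ample class} is a positive rational multiple of the first
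Chern class of an ample line bundle. Pullbacks along projections are omitted from
the notation. A product of polarized varieties is polarized by the sum of the
given classes. A class $x\otimes y$ on $X\times Y$ acts as the operator
$v\mapsto(\int_Xvx)y.$
\end{anitem}

\begin{anitem}\label{inputs}
We use the following theorems, for $X$ of dimension $n.$

(HL) (\cite{Del}, 4.1.1) For $h$ ample and $i\le n,$ the map
$h^{n-i}:H^i(X)\to H^{2n-i}(X)$ is bijective.

(WL) (\cite{Mi1}, VI.7.1) Let $Y\subset X$ be obtained by taking successive
smooth hyperplane sections. Then $H^i(X)\to H^i(Y)$ is bijective for $i<\dim Y.$
Dually, the Gysin map is injective on $H^i(Y)$ for $i>\dim Y.$ So a class $v$ of
degree $>\dim Y$ with $[Y]v=0$ has $v|_Y=0.$

(KM) (\cite{KM}, Theorem 2) If $k=\Fp,$ the K\"unneth projectors of $X$ are
algebraic.
\end{anitem}

\begin{anitem}\label{form}
Let $h$ be ample on $X.$ A class $y\in H^{n-j}(X),\ j\ge0,$ is \textit{primitive}
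if $h^{j+1}y=0.$ By (HL), $H^*(X)$ is a representation of $SL_2$ with raising
operator $h.$ The Weyl element acts by
$$
w(h^ay)=(-1)^a\frac{a!}{(j-a)!}\,h^{j-a}y\qquad(y\text{ primitive},\ 0\le a\le j),
$$
and $w_{X\times X'}=w_X\otimes w_{X'}.$ The form $\int_Xx\cdot w(x')$ on $H^i(X)$
is non-degenerate and $(-1)^i$-symmetric, and the Lefschetz decomposition is
orthogonal for it. The \textit{Hodge form} on $H^{2d}(X)$ is
$$
\langle x,x'\rangle=\langle x,x'\rangle_h=(-1)^d\int_Xx\cdot w(x').
$$
It is multiplicative for exterior products of classes of even degree. For
$y\in H^{2m}(X)$ primitive and $j=n-2m,$ we have
\begin{equation}\label{string}
\langle h^ay,h^ay\rangle=\frac{a!}{(j-a)!}\,(-1)^m\int_Xh^jy^2.
\end{equation}
\end{anitem}

\begin{anitem}\label{motivated}
Let $(Y,h)$ be a polarized variety of dimension $n.$ Let
$\theta^i_{Y,h}:H^i(Y)\to H^{2n-i}(Y)$ be $h^{n-i}$ if $i\le n,$ and the inverse
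of $h^{i-n}$ if $i>n.$ We extend it by zero in the other degrees and regard it as
a class on $Y\times Y.$ A class on $X$ is \textit{motivated} if it is a
$\bb Q$-linear combination of classes
$$
u_*(\theta_1\times\cdots\times\theta_e),\qquad e\ge0,
$$
where each $\theta_a$ is some $\theta^i_{Y,h}$ (with $Y,h,i$ depending on $a$)
and $u$ is a homogeneous algebraic correspondence. The motivated cycles of
(\cite{An}, \S2), with rational coefficients, are of this form. Motivated classes
are stable under products, pullbacks and pushforwards, hence under composition of
correspondences. The motivated classes on a point form the $\bb Q$-algebra $\s Q.$

The K\"unneth projectors $\theta^{2n-i}\theta^i$ are motivated. For $i\le n,$ so
is the projector $h\,\theta^{2n-i+2}h^{n-i+1}$ of $H^i$ onto $hH^{i-2}.$ Hence the
primitive components of a motivated class are motivated, and so is $w.$ By the
Lefschetz trace formula, a motivated endomorphism of $H^i(X)$ has its trace, and
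therefore its determinant, in $\s Q.$
\end{anitem}

\begin{anitem}\label{specialize}
Finitely many varieties, ample line bundles and cycles over $k$ can be spread out
over a finitely generated $\Fp$-algebra and specialized at a closed point. Smooth
proper base change identifies the cohomology rings, compatibly with traces and
cycle classes. So $\s Q$ is the same for $k$ as for $\Fp,$ and (\ref{main}) and
its corollaries reduce to that case. From now on, $k=\Fp.$
\end{anitem}
\end{conventions}

\section{The source of the signs: eigenvalues of pencils}\label{sec-pencil}

By a \textit{pencil} we mean a morphism $f:X\to\bb P^1,$ with $X$ a variety, that
is smooth outside the fibers over a finite set of \textit{critical values}. As
$f$ is proper, it is enough that $f$ be smooth along one fiber. We also write
$f\in H^2(X)$ for the pullback of the class of a point, so $f^2=0.$

If two pencils $X_1,X_2$ have no common critical value, then
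$X_1\times_{\bb P^1}X_2$ is a variety of dimension $\dim X_1+\dim X_2-1,$ since
near each point it is smooth over one of the two factors. We can always arrange
this by composing one pencil with an automorphism of $\bb P^1.$

\begin{definition}\label{S}
Let $S$ be the set of $\sigma\in\Ql$ for which there exist a pencil
$f:X\to\bb P^1$ with $n=\dim X\ge1,$ an ample class $\omega$ on $X,$ and a
non-zero $v\in H^{n-1}(X),$ such that
$$
\omega v=\sigma fv.
$$
\end{definition}

\begin{theorem}\label{semiring}
The set $S$ contains $\bb Q_{>0},$ does not contain $0,$ and is closed under
addition and multiplication.
\end{theorem}

\begin{proof}
For the first claim take $X=\bb P^1$ and $v=1.$ In (\ref{S}) we have
$\omega v\ne0$ by (HL). Hence $\sigma\ne0$ and $fv\ne0.$ In particular, $v$ has
non-zero restriction to every non-critical fiber.

Let $(X_a,f_a,\omega_a,v_a),$ with $\dim X_a=n_a,$ give $\sigma_a\in S$ for $a=1,2.$

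\textit{Sums.} We may assume that $f_1$ and $f_2$ have no common critical value.
Then $X=X_1\times_{\bb P^1}X_2$ is a pencil of dimension $n_1+n_2-1,$ and
$\omega_1+\omega_2$ is ample on it. The class $v=v_1v_2$ has degree $\dim X-1,$
and it is non-zero on a general fiber by the K\"unneth formula. We have
$(\omega_1+\omega_2)v=(\sigma_1+\sigma_2)fv.$

\textit{Products.} Choose $N$ such that $N\omega_1$ is the class of a very ample
line bundle, and choose a non-critical fiber $X_{1,c}$ of $f_1.$ Two general
sections of the bundle define a hyperplane section
$$
X'\subset X_1\times\bb P^1
$$
of class $N\omega_1+g,$ where $g$ is the second projection. By Bertini's theorem,
$X'$ and $X'_c=X'\cap(X_{1,c}\times\bb P^1)$ are smooth, of dimensions $n_1$ and
$n_1-1,$ and $g$ is a pencil on both. Since
$f_1\omega_1v_1=\sigma_1f_1^2v_1=0,$ on $X_1\times\bb P^1$ we have
$$
(N\omega_1+g)(g-N\sigma_1f_1)v_1=Ng(\omega_1-\sigma_1f_1)v_1=0.
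$$
The class $(g-N\sigma_1f_1)v_1$ has degree $n_1+1>\dim X'.$ So (WL) gives
\begin{equation}\label{two-pencils}
gv_1=N\sigma_1f_1v_1\qquad\text{on }X'.
\end{equation}

We may assume that the critical values of $f_2$ avoid those of $g$ on $X'$ and on
$X'_c.$ Let $X$ be the fiber product of $g:X'\to\bb P^1$ and
$f_2:X_2\to\bb P^1.$ It is a variety of dimension $n_1+n_2-1,$ closed in
$X_1\times X_2.$ The map $f_1:X\to\bb P^1$ is a pencil, because its fiber
$X'_c\times_{\bb P^1}X_2$ over $c$ is smooth of codimension one.

Put $v=v_1v_2.$ A general fiber of $g$ on $X$ is the product of a hyperplane
section of $X_1$ and a fiber of $f_2.$ As $\omega_1v_1\ne0$ and $f_2v_2\ne0,$ the
class $v$ is non-zero on it. On $X$ we have $f_2=g,$ so by (\ref{two-pencils})
$$
\omega_1v=\sigma_1f_1v,\qquad f_2v=N\sigma_1f_1v,\qquad
\omega_2v=N\sigma_1\sigma_2f_1v.
$$
For a small rational $\varepsilon>0,$ the class
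$\omega=\varepsilon\omega_1+(\omega_2-\varepsilon f_2)/N$ is ample on $X,$ and
$\omega v=\sigma_1\sigma_2f_1v.$
\end{proof}

\begin{corollary}\label{character}
Let $R$ be the set of $a\in\Ql$ such that $N+a$ and $N-a$ belong to $S$ for some
rational $N>0.$ Then $R$ is a $\bb Q$-algebra, and there is a ring homomorphism
$\varphi:R\to\bb R$ such that $|\varphi(a)|\le N$ whenever $N\in\bb Q$ and
$N\pm a\in S.$
\end{corollary}

\begin{proof}
By (\ref{semiring}), $R$ is a $\bb Q$-vector space containing $1.$ It is a ring
because
$$
2(NM\pm ab)=(N+a)(M\pm b)+(N-a)(M\mp b).
$$
The cone $R^+=(R\cap S)\cup\{0\}$ contains no negative rational number, since
$0\notin S.$ Hence
$$
\rho(a)=\inf\{N\in\bb Q:N-a\in R^+\}
$$
is a finite sublinear function on the $\bb Q$-vector space $R,$ with
$\rho(\pm1)=\pm1.$ The Hahn--Banach theorem gives a $\bb Q$-linear map
$\psi:R\to\bb R$ with $\psi\le\rho.$ Then $\psi(1)=1$ and $\psi(R^+)\ge0.$

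The $\bb Q$-linear maps with these two properties form a non-empty compact convex
subset of $\bb R^R.$ Let $\varphi$ be an extreme point of it. Suppose that $a$ and
$1-a$ lie in $R^+,$ and that $0<\varphi(a)<1.$ Then $\varphi$ is a convex
combination of the two maps
$$
b\mapsto\frac{\varphi(ab)}{\varphi(a)},\qquad
b\mapsto\frac{\varphi((1-a)b)}{\varphi(1-a)},
$$
which lie in the same set. So $\varphi(ab)=\varphi(a)\varphi(b)$ for all $b.$
This applies to $a=\frac12+\varepsilon a'$ for any $a'\in R$ and small rational
$\varepsilon>0.$ Thus $\varphi$ is multiplicative. The bound follows from
$\varphi(N\pm a)\ge0.$
\end{proof}

We fix such a $\varphi$ for the rest of the paper.

\section{Positivity of motivated classes over $\Fp$}\label{sec-positive}

We first treat algebraic classes that are killed by the polarization. Such a
class is $h^jy$ for a primitive class $y.$ We do not require $y$ to be algebraic,
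and this freedom is what allows us to reach all motivated classes afterwards.

\begin{lemma}\label{bundle}
Let $\gamma$ be a homogeneous algebraic class of positive degree on a connected
variety $Z.$ There is an integer $a>0$ such that, for all large $r,$ some vector
bundle $\s E$ of rank $r$ on $Z$ has $\mathrm{ch}(\s E)=r+a\gamma$ in $H^*(Z).$
\end{lemma}

\begin{proof}
The Chern character $K_0(Z)_{\bb Q}\to CH^*(Z)_{\bb Q}$ is bijective
(\cite{Ful}, 15.2.16). So it suffices to show that, for every vector bundle
$\s F,$ the class $-[\s F]$ is that of a vector bundle modulo trivial bundles.
For a sufficiently ample line bundle $\s L$ there are exact sequences of vector
bundles
$$
0\to\s F\to\s L^{\oplus b}\to\s F'\to0,\qquad
0\to\s F''\to\s O^{\oplus c}\to\s L\to0.
$$
Then $-[\s F]=[\s F']+b[\s F'']-bc[\s O].$
\end{proof}

\begin{proposition}\label{key}
Let $X$ be a connected variety of dimension $n,$ let $x\in H^{2d}(X)$ be
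algebraic, and let $h$ be an ample class with $hx=0.$

(i) We have $\langle x,x\rangle_h\in R$ and $\varphi(\langle x,x\rangle_h)\ge0.$

(ii) If $h_0$ and $h-h_0$ are ample, then
$\varphi(\langle x,x\rangle_h)\le C\int_Xh^n,$ where $C$ depends only on
$X,x$ and $h_0.$
\end{proposition}

\begin{proof}
For (i) we may take $h_0=h/2,$ so we prove both parts together. Assume $x\ne0.$
By (HL) we have $j:=2d-n\ge0$ and $x=h^jy,$ with $y\in H^{2m}(X)$ primitive and
$m=n-d.$ Put $\nu=\int_Xxy.$ By (\ref{string}),
$$
\langle x,x\rangle_h=(-1)^mj!\,\nu.
$$
If $m=0,$ this equals $n!(\int_Xx)^2/\int_Xh^n,$ and both claims are clear since
$\int_Xh^n\ge\int_Xh_0^n.$ Assume $m\ge1.$

\textit{Step 1: a projective bundle.} Let $f$ be the fiber class on
$X\times\bb P^1.$ Apply (\ref{bundle}) to $\gamma=fx,$ with $r>d.$ Since $f^2=0,$
the total Chern class of $\s E$ is $1+(-1)^dd!\,afx.$ Let $W$ be the projective
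bundle of $\s E,$ of dimension $n+r,$ and let $\xi$ be the relative hyperplane
class. Choose an integer $t>0$ such that $\xi+t(h_0+f)$ is ample. These choices
do not depend on $h.$

Replacing $x$ by a fixed non-zero integer multiple, and $h$ by $th,$ multiplies
$\langle x,x\rangle_h$ and $\int_Xh^n$ by fixed positive rational numbers. So we
may assume that
\begin{equation}\label{ring}
H^*(W)=H^*(X)[f,\xi]\big/\big(f^2,\ \xi^r-fx\,\xi^{r-1-d}\big),
\end{equation}
and that $\omega=\eta+tf$ is ample on $W,$ where $\eta=h+\xi.$ By (\ref{ring}),
for $g\in H^*(X)$ and $e\ge0,$
\begin{equation}\label{integral}
\int_Wg\,\xi^e=
\begin{cases}
\int_Xgx&\text{if }e=r+d,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\textit{Step 2: an operator with eigenvalues in $S+\bb Q.$} Let
$$
A=H^*(W)/(f)=H^*(X)[\xi]/(\xi^r)=H^*(X\times\bb P^{r-1}).
$$
We lift elements of $A$ to $H^*(W)$ as polynomials of degree $<r$ in $\xi,$ so
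that $H^*(W)=A\oplus fA.$ Put $s=r-1+j.$ Then $X\times\bb P^{r-1}$ has dimension
$2m+s,$ and $\eta$ is ample on it. Let $P\subset A^{2m}$ be the primitive part,
that is, the kernel of $\eta^{s+1}$ in $A.$ By (HL), the form
$$
\beta(v,v')=\int_{X\times\bb P^{r-1}}\eta^svv'
$$
is non-degenerate on $P,$ and $A^{2m+2s}=\eta^sP\oplus\eta^{s+1}A^{2m-2}.$ For
$v\in P,$ the product $\eta^{s+1}v,$ computed in $H^*(W),$ lies in $fA^{2m+2s}.$
So there is a unique endomorphism $T$ of $P$ such that
\begin{equation}\label{T}
\eta^{s+1}v\equiv f\eta^s\,Tv\pmod{f\eta^{s+1}A^{2m-2}}.
\end{equation}

We claim that $(s+1)t+\tau\in S$ for every eigenvalue $\tau$ of $T.$ By (\ref{T}),
we can add an element of $fA^{2m-2}$ to an eigenvector and get a non-zero
$v\in H^{2m}(W)$ with $\eta^{s+1}v=\tau f\eta^sv.$ Since
$\omega^{s+1}=\eta^{s+1}+(s+1)tf\eta^s$ and $f\omega^s=f\eta^s,$ this reads
$$
\omega^s(\omega-\sigma f)v=0,\qquad\sigma=(s+1)t+\tau.
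$$
Let $Y\subset W$ be the intersection of $s$ general divisors in a very ample
multiple of $\omega.$ By Bertini's theorem, $Y\to\bb P^1$ is a pencil, of
dimension $2m+1.$ By (WL), $v|_Y\ne0$ and $(\omega-\sigma f)v|_Y=0.$ So
$\sigma\in S.$

\textit{Step 3: two eigenvalues of $T.$} Write elements of $P$ as
$v=\sum_{i=0}^mv_i\xi^i,$ with $v_i\in H^{2m-2i}(X).$ Note that $v_m$ is a scalar.
Multiply (\ref{T}) by $v'\in P$ and integrate over $W.$ Using (\ref{integral}),
$hx=0$ and $s+1+m=r+d,$ we find
\begin{equation}\label{matrix}
\beta(Tv,v')=\int_W\eta^{s+1}vv'=\sum_{i+i'=m}\int_Xx\,v_iv'_{i'}.
\end{equation}

Since $h^{j+1}y=0$ and $s+1=r+j,$ the class $y$ lies in $P.$ For the same reason,
\begin{equation}\label{y}
\beta(y,v')=\binom sj\int_Xxv'_0\qquad(v'\in P).
\end{equation}

The subring $\bb Q[h,\xi]\subset A$ is the rational cohomology ring of the complex
variety $\bb P^n\times\bb P^{r-1}.$ Its primitive part in degree $2m$ is a line,
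as $m\le\min(n,r-1).$ Let $z$ be a generator. Its coefficient $z_m$ is non-zero.
Otherwise $z=hz',$ with $z'$ of degree $2m-2$ killed by $\eta^{s+1}$ in the
cohomology of $\bb P^{n-1}\times\bb P^{r-1},$ and hard Lefschetz there gives
$z'=0.$ We normalize $z_m=1.$ The classical Hodge--Riemann relations for
$\bb P^n\times\bb P^{r-1}$ give
$$
\beta(z,z)=(-1)^m\kappa\int_Xh^n,
$$
with $\kappa\in\bb Q_{>0}$ depending only on $n,m,r.$

The space $H^*(X)$ is the direct sum of $\Ql[h]$ and its orthogonal complement
for the Poincar\'e pairing. The complement is stable under $h$ and has no part of
degree $0.$ So every $v'\in P$ is the sum of $v'_mz$ and a polynomial in $\xi$
with coefficients in the complement. Hence
\begin{equation}\label{z}
\beta(z,v')=\beta(z,z)\,v'_m\qquad(v'\in P).
\end{equation}

For $i<m$ the coefficient $z_i$ is divisible by $h.$ So (\ref{matrix}) gives
$\beta(Ty,v')=\nu v'_m$ and $\beta(Tz,v')=\int_Xxv'_0.$ Comparing with (\ref{y})
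and (\ref{z}), we get
$$
Ty=\frac{\nu}{\beta(z,z)}\,z,\qquad Tz=\binom sj^{-1}y.
$$
The vectors $y$ and $z$ are independent, since $y_m=0.$ On their span, $T$ has
eigenvalues $\tau$ and $-\tau,$ where $\tau^2=\nu/\big(\binom sj\beta(z,z)\big).$
That is,
$$
\langle x,x\rangle_h=j!\binom sj\kappa\Big(\int_Xh^n\Big)\tau^2.
$$
By Step 2, both $(s+1)t\pm\tau$ lie in $S.$ By (\ref{character}), $\tau\in R$ and
$0\le\varphi(\tau)^2\le(s+1)^2t^2.$ This proves (i) and (ii).
\end{proof}

Part (i) also holds for disconnected $X,$ by summing over the components. Next we
clear the denominators of a motivated class.

\begin{blank}\label{delta}
Let $(Y,h)$ be a polarized variety of dimension $n,$ and let $\epsilon\in\{0,1\}.$
Put
$$
V=\bigoplus_iH^i(Y),\qquad V'=\bigoplus_iH^{2n-i}(Y),
$$
where $i$ runs over the integers $<n$ of parity $\epsilon.$ Let $e_1,\dots,e_b$
be a homogeneous basis of $V,$ and let $e'_1,\dots,e'_b$ be the basis of $V'$ with
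$\int_Ye_ae'_c=\delta_{ac}.$ Let $G=(g_{ac})$ be the matrix of the isomorphism
$\Theta=\sum_i\theta^i_{Y,h}:V\to V',$ so that $\Theta e_a=\sum_cg_{ac}e'_c.$
Write $\Alt$ for the signed sum over all permutations of $b$ tensor factors. Put
$$
E=\Alt(e'_1\otimes\cdots\otimes e'_b),\qquad
\delta_h=\delta_{Y,h,\epsilon}=\det(G)\,E\otimes E\in H^*(Y^{2b}).
$$
This class is homogeneous of even degree. If $b=0$ it is the class $1$ on a point.
\end{blank}

\begin{lemma}\label{cramer}
(i) The class $\delta_h$ is algebraic. So is $\theta^{2n-i}_{Y,h}\times\delta_h,$
for every $i<n$ of parity $\epsilon.$

(ii) For every ample class on $Y,$ the induced polarization of $Y^{2b}$ kills
$\delta_h.$

(iii) The number $\langle\delta_h,\delta_h\rangle_h$ is rational, positive and
independent of $h.$
\end{lemma}

\begin{proof}
We may assume $b>0.$

(i) By (KM), the classes
$$
\pi=\sum_ae'_a\otimes e_a,\qquad u=\sum_{a,c}g_{ac}\,e'_a\otimes e'_c
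$$
are algebraic, since they represent the projector onto $V$ and the operator
$\Theta.$ All the tensor factors here have parity $\epsilon.$ So a permutation of
the factors of a power of $Y$ acts on such tensors as the plain permutation, up to
a sign depending only on the permutation. Plain permutations therefore preserve
algebraicity.

In $u^{\otimes b},$ apply $\Alt$ to the $b$ left factors and to the $b$ right
factors. After reordering we get $b!\,\delta_h.$ In
$\pi\otimes\pi\otimes u^{\otimes(b-1)},$ put the $V'$-factor of the first $\pi$
with the left factors, and that of the second $\pi$ with the right factors, and
do the same. By Cramer's rule we get
$$
(b-1)!\,\Big(\sum_{a,c}(G^{-1})_{ca}\,e_c\otimes e_a\Big)\otimes\delta_h.
$$
Up to sign, the sum in parentheses represents
$\Theta^{-1}=\sum_i\theta^{2n-i}_{Y,h}.$ These summands have distinct degrees, so
(i) follows by taking homogeneous components.

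(ii) Multiplication by a class $h'\in H^2(Y)$ is a nilpotent endomorphism of $V'.$
The sum of the pullbacks of $h'$ to $Y^b$ acts on $E$ by the trace of this
endomorphism, which is zero.

(iii) The endomorphism $w\Theta$ of $V$ acts on each summand of the Lefschetz
decomposition by a non-zero rational scalar, given in (\ref{form}). Its determinant
$c$ is thus a non-zero rational number, depending only on $n,\ \epsilon$ and the
Betti numbers of $Y.$ We have
$\det(G)\,w(E)=c\Alt(e_1\otimes\cdots\otimes e_b),$ so
$$
\langle\delta_h,\delta_h\rangle_h
=\pm\Big(\det(G)\int_{Y^b}E\cdot w(E)\Big)^2=\pm(c\,b!)^2.
$$
The sign is $+$ by (i), (ii) and (\ref{key}i).
\end{proof}

\begin{blank}
\textit{Proof of theorem (\ref{main}i).} We show that
$\langle x,x\rangle_h\in R$ and $\varphi(\langle x,x\rangle_h)\ge0$ for every
motivated $x\in H^{2d}(X).$ The primitive components of $x$ are motivated, and the
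Lefschetz decomposition is orthogonal. So by (\ref{string}) we may assume that
$hx=0.$

Write $x$ as in (\ref{motivated}). The factors $\theta^i_{Y,h'}$ with
$i\le\dim Y$ are algebraic by (KM). For each occurrence of a factor with
$i>\dim Y,$ take the class $\delta_{Y,h',\epsilon}$ with $\epsilon\equiv i\pmod2.$
Let $\delta$ be the exterior product of all these classes; it lives on a polarized
product $Z.$ By (\ref{cramer}), the class $x\times\delta$ is algebraic and is
killed by the polarization of $X\times Z,$ and
$\langle\delta,\delta\rangle\in\bb Q_{>0}.$ The claim follows from (\ref{key}i),
because
$$
\langle x\times\delta,x\times\delta\rangle
=\langle x,x\rangle_h\,\langle\delta,\delta\rangle.
$$
When $X$ is a point, the claim says that $a^2\in R$ for all $a\in\s Q.$ Applying
this to $a$ and $a+1$ gives $\s Q\subset R.$ The restriction of $\varphi$ to
$\s Q$ is the required homomorphism. \qed
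\end{blank}

\begin{blank}
\textit{Proof of theorem (\ref{main}ii).} We first construct $\jmath.$ Let
$\mathfrak m$ be the kernel of
$\varphi\otimes\mathrm{id}:\s Q\otimes_{\bb Q}\bb R\to\bb R,$ and let
$\mathfrak p\subset\mathfrak m$ be a minimal prime. Since
$\s Q\otimes_{\bb Q}\bb R$ is flat over the domain $\s Q,$ we have
$\mathfrak p\cap\s Q=0.$ The residue field at $\mathfrak p$ has the cardinality of
the continuum. The ring $\s Q$ is countable, so this field embeds in $\Ql$ over
$\s Q.$ Restricting to $\bb R$ gives $\jmath.$ By construction, an element of
$\s Q\otimes_{\bb Q}\bb R$ with non-zero image in $\bb R$ has non-zero image in
$\Ql.$

We may assume that $X$ is connected. Put $h_t=\sum t_ah_a$ and $h=\sum h_a.$ Fix a
parity $\epsilon$ and a basis as in (\ref{delta}), with $Y=X.$ Let $G(t)$ be the
matrix of $\sum_ih_t^{n-i}:V\to V',$ and put
$$
D(t)=\det G(t)/\det G(1,\dots,1).
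$$
By (\ref{motivated}), this is a polynomial in $t$ with coefficients in $\s Q.$ Let
$D^{\varphi}\in\bb R[t]$ be its image under $\varphi.$ It suffices to show that
$D^{\varphi}$ has no zero in $\bb R_{>0}^e.$

For $t\in\bb Q_{>0}^e$ we have $\delta_{h_t}=D(t)\delta_h.$ By (\ref{cramer}iii),
$$
D^{\varphi}(t)^2\cdot\varphi\big(\langle\delta_h,\delta_h\rangle_{h_t}\big)
$$
is a positive constant. Let $\varepsilon\in(0,1)$ be rational, and let $t$ run over
the rational points of $[\varepsilon,1/\varepsilon]^e.$ Then
$h_t-\varepsilon h/2$ is ample, and the polarization induced by $h_t$ kills the
fixed algebraic class $\delta_h$ on $X^{2b}.$ By (\ref{key}ii), the second factor
above is bounded. So $|D^{\varphi}|$ has a positive lower bound on these rational
points, and by continuity on the whole box. As $\varepsilon$ is arbitrary, the
result follows. \qed
\end{blank}

Now we give the applications. Let $(X,h)$ be a polarized variety of dimension $n,$
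over any algebraically closed field of characteristic $p,$ with Betti numbers
$b_i.$ For $u\in\mathrm{End}\,H^i(X),$ let $u^{\dagger}$ be the adjoint of $u$ for
the form $B(x,y)=\int_Xx\cdot w(y).$

\begin{corollary}\label{trace}\emph{(Weil's inequality in every dimension)}
For every motivated endomorphism $u$ of $H^i(X),$ in particular for one induced by
an algebraic correspondence, we have $\varphi(\Tr(uu^{\dagger}))\ge0.$
\end{corollary}

\begin{proof}
Assume $b_i>0,$ and regard endomorphisms of $H^i(X)$ as classes in
$H^{2n}(X\times X).$ Then $\langle u,u'\rangle=\pm\Tr(uu'^{\dagger}),$ with a sign
depending only on $n$ and $i.$ Indeed, for $u=w(x)\otimes y$ and
$u'=w(x')\otimes y',$ both sides equal $B(x,x')B(y,y')$ up to such a sign.
Applying (\ref{main}i) to the identity of $H^i(X)$ shows that the sign is $+.$
Then apply (\ref{main}i) to $u.$
\end{proof}

\begin{corollary}\label{serre}\emph{(version of \cite{Se} for correspondences in
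characteristic $p$)}
Let $u$ be an algebraic correspondence of degree $0$ on $X,$ and let
$q\in\bb Q_{>0}.$ Suppose that $u(hx)=q\,h\,u(x)$ and
$\int_Xu(x)u(y)=q^n\int_Xxy$ for all $x,y.$ Then the characteristic polynomial of
$u$ on $H^i(X)$ has rational coefficients, and all its complex roots have absolute
value $q^{i/2}.$
\end{corollary}

\begin{proof}
Let $u_i$ be the action on $H^i(X).$ The numbers $\Tr(u_i^e),\ e\ge1,$ are rational
by (KM) and (\ref{specialize}). The first hypothesis gives $uw=q^{n-i}wu$ on
$H^i(X),$ and then the second gives $u_iu_i^{\dagger}=q^i.$ By (\ref{trace}) and
the Cauchy--Schwarz inequality,
$$
\Tr(u_i^e)^2\le\Tr\big(u_i^e(u_i^e)^{\dagger}\big)\cdot b_i=b_i^2q^{ie}.
$$
So every root has absolute value $\le q^{i/2}.$ Equality holds because
$\det(u_i)^2=q^{ib_i}.$
\end{proof}

For polarized endomorphisms, (\ref{serre}) is due to J.~Xie (preprint, 2025), by a
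different method. Here $u$ need not be effective or multiplicative.

\begin{corollary}\label{index}\emph{(index theorem for all algebraic classes)}
Let $2d\le n.$ If the form $(-1)^d\int_Xh^{n-2d}xx'$ is negative definite on a
$\bb Q$-vector space $U$ of algebraic classes in $H^{2d}(X),$ then
$$
\dim_{\bb Q}U\le b_{2d-2}-b_{2d-4}+b_{2d-6}-\cdots.
$$
\end{corollary}

\begin{proof}
We may assume that $U$ is finite-dimensional. Write $x=\sum_ah^ax_a$ with $x_a$
primitive. Then
$$
(-1)^d\int_Xh^{n-2d}xx'=\sum_a(-1)^a(n-2d+2a)!\,\langle x_a,x'_a\rangle.
$$
So the rational Gram matrix of a basis of $U$ is $M^+-M^-,$ where $M^+$ and $M^-$
collect the even and the odd $a$ and have entries in $\s Q.$ It also equals
$\varphi(M^+)-\varphi(M^-),$ and $\varphi(M^+)$ is positive semi-definite by
(\ref{main}i). Hence $\varphi(M^-)$ is positive definite, and $\det M^-\ne0.$ The
rank of $M^-$ over $\Ql$ is at most $\sum_{a\text{ odd}}(b_{2d-2a}-b_{2d-2a-2}),$
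which is the stated bound.
\end{proof}

\begin{remark}\label{limits}
The maps $\varphi$ and $\jmath$ serve all varieties at once, but they are obtained
by non-constructive choices. We have not shown that $\varphi$ is injective, nor
that $\s Q=\bb Q.$ By the Cauchy--Schwarz inequality, equality holds in
(\ref{main}i) exactly when $\varphi(\int_Xxx')=0$ for all motivated $x'.$ Our
argument does not show that such an $x$ is zero in $\ell$-adic cohomology. So it
does not give the strict positivity conjectured by Grothendieck, nor the
conjecture of Lefschetz type.
\end{remark}

\end{document}
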